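\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\CP}{{\mathbb{CP}}}
\newcommand{\E}{{\mathbf E}}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\ddbar}{\partial\bar\partial}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\fcal}{\mathcal F}
\newcommand{\ical}{\mathcal I}
\newcommand{\lcal}{\mathcal L}
\newcommand{\scal}{\mathcal S}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\phi}{\varphi}
\newcommand{\szego}{Szeg\H{o} }
\newcommand{\kahler}{K\"ahler }
\newtheorem{maintheo}{{\sc Theorem}}
\newtheorem{maincor}[maintheo]{{\sc Corollary}}
\newtheorem{theo}{{\sc Theorem}}[section]
\newtheorem{lem}[theo]{{\sc Lemma}}
\newtheorem{prop}[theo]{{\sc Proposition}}

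\title[Universality at the edge of the forbidden region]
{Conditioned random zeros on complex manifolds: universality at the edge of the forbidden region}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Conditioning Gaussian random holomorphic sections of $L^N$ to vanish to order $tN$ along a subvariety $V$ divides the manifold into an allowed region and a forbidden region. We prove that on the interface between them the conditional \szego kernel has a universal scaling limit, given by the Gaussian error function, and we deduce the limiting conditional distribution of zeros in every codimension. The dimension, the smooth positively curved metric and the subvariety are arbitrary, and no symmetry is assumed. The interfaces are the level sets of a Lipschitz function, and the limit holds at every point where this function has a nonzero differential. The main step is a one-sided Hessian estimate for a Monge--Amp\`ere geodesic ray.
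\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the zeros of Gaussian random holomorphic sections of a high power $L^N$ of a positive line bundle, when the sections are conditioned to vanish along a subvariety $V$ to an order proportional to $N$. Shiffman, Zelditch and Zhong \cite{SZZ} treated the condition of a single zero at a point. They showed that it is felt at distance $N^{-1/2}$ from the point, and they obtained a universal scaling limit there from the conditional \szego kernel. A zero of order $tN$ has a macroscopic effect. It creates a \emph{forbidden region} around $V$, where the conditioned sections are exponentially small, and leaves an \emph{allowed region}, where the condition is invisible to leading order. The problem is then to find the scaling limit on the interface between the two.

When the data are invariant under a holomorphic circle action, the transition is described by the error function \cite{RS,ZZ1}. The same is true on Riemann surfaces with real-analytic data \cite{HW2}. These papers leave open whether the law is universal for vanishing conditions in higher dimensions. Without symmetry there is no explicit basis of the conditioned space, and the interface is a free boundary for the complex Monge--Amp\`ere equation. We show that the law is universal.

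We first fix the setting. Let $(L,h)\to M$ be a positive Hermitian holomorphic line bundle over a connected compact complex manifold of dimension $m$, with \kahler form $\om=\frac i2\Theta_h$. We write $dd^c=\frac i2\ddbar$. Let $V\subsetneq M$ be any nonempty closed subscheme, with ideal sheaf $\ical$. Choose sections $g_i$ generating $L^q\otimes\ical$ for some $q$, scaled so that $\rho=\sum|g_i|^2_{h^q}\le1$. For real $l\ge0$, the space of sections vanishing to order $l$ along $V$ is
$$\scal_N^l=\{\si\in H^0(M,L^N):\ |\si|^2_{h^N}=O(\rho^l)\}.$$
For a submanifold $V$ this is the usual notion. The \emph{conditional \szego kernel} $\Pi_N^l$, also called the partial Bergman kernel, is the kernel of the orthogonal projection onto $\scal^l_N$. Thus $\Pi_N^0=\Pi_N$ is the \szego kernel.

The two regions are defined by the envelopes
\begin{equation}\label{env}
\phi_t=\sup\{\phi:\ \phi\text{ is $\om$-psh},\ \phi\le0,\ \phi\le t\log\rho+O(1)\}
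\end{equation}
and by the function
$$H(z)=\sup\{t\ge0:\ \phi_t(z)=0\}.$$
Our first result gives the regularity of $H$ and identifies the interface at order $tN$ as the level set $\{H=t\}$.

\begin{maintheo}\label{unscaled}
The function $H$ is Lipschitz, and $dd^cH\le C\om$ for some constant $C$. There is $c>0$ such that for all $z\in M$ and $t\ge0$,
$$\frac{\Pi_N^{tN}(z,z)}{\Pi_N(z,z)}=\begin{cases}1+o(1)&\text{if }t<H(z),\\[2pt]
O\big(e^{-cN(t-H(z))^2}\big)&\text{if }t>H(z).\end{cases}$$
\end{maintheo}

The dichotomy itself is known in various forms \cite{B1,CM,F}. What we need is the regularity.

We call $z$ a \emph{regular point} if $H$ is differentiable at $z$ and $dH_z\ne0$. At such a point we choose a normal chart $\zeta$ (see \S\ref{geom}) in which
\begin{equation}\label{adapted}
dH_z=a\,(d\zeta_1+d\bar\zeta_1),\qquad a=\tfrac12|\nabla H(z)|.
\end{equation}
We let $\wh\Pi^l_N(v,v')$ denote $(\pi/N)^m\,\Pi_N^l$, written in the frame of this chart and in the scaled coordinates $v=\sqrt N\zeta$. For the full \szego kernel, $\wh\Pi_N^0(v,v')\to e^{v\cdot\bar v'}$. Let
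$$\Phi(y)=\frac1{\sqrt{2\pi}}\int_{-\infty}^ye^{-\xi^2/2}\,d\xi,$$
regarded as an entire function. The main result is the following.

\begin{maintheo}\label{scaled}
Let $z$ be a regular point, let $x\in\R$, and suppose that $l_N=NH(z)+xa\sqrt N+o(\sqrt N)$. Then
$$\wh\Pi_N^{l_N}(v,v')\ \longrightarrow\ K_x(v,v'):=e^{v\cdot\bar v'}\,\Phi(v_1+\bar v_1'-x)$$
locally uniformly on $\C^m\times\C^m$. If $H$ is $C^1$ and has no critical points on an open set, the convergence is uniform for $z$ in compact subsets of that set.
\end{maintheo}

The hypothesis holds at almost every point of almost every interface.

\begin{maincor}\label{ae}
\begin{enumerate}
\item[(i)] For almost every $t\in(0,\max H)$, the interface $\{H=t\}$ has positive $(2m-1)$-dimensional Hausdorff measure, and $\wh\Pi_N^{tN}\to K_0$ at almost every one of its points.
\item[(ii)] If $V$ is a submanifold, then for every sufficiently small $t>0$ we have $\wh\Pi_N^{tN}\to K_0$ uniformly along the whole interface.
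\end{enumerate}
\end{maincor}

Part (ii) uses a regularity theorem of Ross and Witt Nystr\"om \cite{RW2}, recalled in \S\ref{corproofs}.

Now let $\si_1,\dots,\si_k$ be independent Gaussian sections, where $1\le k\le m$. The conditional expected zero current is
$$K_k^N(\,\cdot\,|V,l)=\E\big[Z_{\si_1,\dots,\si_k}\ \big|\ \si_1,\dots,\si_k\in\scal_N^l\big].$$

\begin{maincor}\label{zeros}
Under the hypotheses of Theorem \ref{scaled}, in the scaled coordinates,
$$K_k^N(\,\cdot\,|V,l_N)\ \longrightarrow\ \Big(\frac i{2\pi}\ddbar\big[|v|^2+\log\Phi(v_1+\bar v_1-x)\big]\Big)^k$$
in $C^\infty$ on compact subsets of $\C^m$.
\end{maincor}

\subsection{The conditional density across the interface}
For $k=m$, the limit in Corollary \ref{zeros} is the unconditioned density multiplied by
$$\kappa(y)=1+(\log\Phi)''(y),\qquad y=v_1+\bar v_1-x.$$
This is the variance of a standard normal variable conditioned to exceed $-y$. Hence $\kappa<1$, with $\kappa(0)=1-2/\pi$ and $\kappa(+\infty)=1$, while $\kappa(y)\sim y^{-2}$ as $y\to-\infty$. So the zeros enter the forbidden region with an inverse square tail, although the sections have Gaussian decay there. The profile is the same in every dimension. In contrast, the density found in \cite{SZZ} near a single prescribed zero behaves like $\frac12|v|^{2-2m}$.

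The ratio $\Pi_N^l(z,z)/\Pi_N(z,z)$, as a function of $l$, is the tail of a probability distribution: the law of the vanishing order in the coherent state at $z$. Theorem \ref{unscaled} is the law of large numbers for this distribution. Theorem \ref{scaled} at $v=v'=0$ is the central limit theorem, with mean $NH(z)$ and variance $\frac N4|\nabla H(z)|^2$. We do not obtain a rate of convergence, and we make no claim at points that are not regular.

\subsection{Earlier work and the method}
Allowed and forbidden regions for random zeros appear in the work of Shiffman and Zelditch on Newton polytopes \cite{SZ1}. Leading-order asymptotics under vanishing conditions are due to Berman \cite{B1}; see also \cite{CM,F}. Toric partial kernels were studied in \cite{PoS}, and the error function law under circle symmetry is due to Ross--Singer \cite{RS} and Zelditch--Zhou \cite{ZZ1}. Zelditch and Zhou also proved the law without symmetry for spectral subspaces of Toeplitz operators \cite{ZZ2}, where a smooth Hamiltonian is given in advance. In dimension one, edge universality is due to Hedenmalm and Wennman \cite{HW1,HW2}. To our knowledge, Theorem \ref{scaled} is the first such result for vanishing conditions on general manifolds of dimension $m\ge2$. In \S\ref{droplet} we apply it to weighted polynomials on $\C^m$.

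The proof uses a geodesic ray $u_s$ of \kahler potentials with initial velocity $H$, of the kind introduced in \cite{PS,RW1}. The ray controls $\scal_N^l$ from both sides (Proposition \ref{two}). One inequality comes from the maximum principle, and the other from the convexity method of Berndtsson and Lempert \cite{BL}. At times $s\sim N^{-1/2}$, both inequalities see only the second order expansion of $u$ at $s=0$. A Paley--Wiener argument then identifies the limit. Cronvall and Wennman \cite{CW} used Paley--Wiener arguments for this purpose in the plane.

The difficulty is that one can expect only $C^{1,1}$ regularity of such rays \cite{CTW}, so the expansion need not exist a priori. We prove the one-sided bound $dd^cu_s\le Cs\,\om$, which refines Laplacian estimates of He \cite{He} and Darvas--Lu \cite{DL}. Liouville's theorem for plurisubharmonic functions then forces the expansion to hold wherever $H$ is differentiable (Lemma \ref{blowup}).

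\section{Background}

\subsection{Complex geometry}\label{geom}
We use the $L^2$ norm $\|\si\|$ defined by $h^N$ and $\Om_M=\om^m/m!$, and we drop the subscript from pointwise norms. An upper semicontinuous function $\phi\in L^1(M)$ is $\om$-psh if it is locally the sum of a psh function and a smooth function and $\om+dd^c\phi\ge0$. If a smooth function $\chi$ touches such a $\phi$ from above at a point, then $\om+dd^c\chi\ge0$ at that point.

A \emph{normal chart} at $z$ consists of holomorphic coordinates $\zeta$ on a ball $|\zeta|<r_0$ centered at $z$, and a holomorphic frame $e$ of $L$, such that
$$\eta:=-\log|e|^2=|\zeta|^2+O(|\zeta|^3),\qquad \eta\ge\tfrac12|\zeta|^2.$$
We choose these charts with $r_0$ and the $C^4$ bounds uniform in $z$. We write $z+\zeta$ for the point with coordinates $\zeta$, and $g_{i\bar j}=\eta_{i\bar j}$ for the coefficients of $\om$.

For $\si=Fe^N$, put $\wh\si(v)=(\pi/N)^{m/2}F(v/\sqrt N)$. Then $\wh\Pi_N^l(v,v')=\sum\wh\si_j(v)\overline{\wh\si_j(v')}$ for any orthonormal basis $\{\si_j\}$ of $\scal_N^l$, and
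\begin{equation}\label{extremal}
\wh\Pi_N^l(v,v)=\sup\{|\wh\si(v)|^2:\ \si\in\scal_N^l,\ \|\si\|\le1\}.
\end{equation}
The diagonal asymptotics $\Pi_N(z,z)\sim(N/\pi)^m$ \cite{Z} give
\begin{equation}\label{sup}
\sup_M|\si|^2\le CN^m\|\si\|^2,\qquad\text{and hence}\qquad \sup_{|v|\le R}|\wh\si(v)|\le C_R\|\si\|.
\end{equation}

Let $\fcal=\fcal(\C^m)$ be the Bargmann--Fock space of entire functions, with norm $\|f\|^2=\pi^{-m}\int|f|^2e^{-|v|^2}dv$. We need the standard peak sections.

\begin{lem}\label{peak}
Let $z_N\in M$, and let $p$ be a polynomial on $\C^m$. There are sections $\si_N^p\in H^0(M,L^N)$ such that, in the charts at $z_N$, we have $\wh\si_N^p\to p$ locally uniformly and $\|\si_N^p\|\to\|p\|$.

Moreover, if $E_N$ are continuous functions on $M$ with $E_N\le C(1+\sqrt N\dist(\cdot,z_N))$, then $\int|\si_N^p|^2e^{E_N}\Om_M$ is bounded. If also $E_N(z_N+v/\sqrt N)\to E(v)$ pointwise, then
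$$\int_M|\si_N^p|^2e^{E_N}\,\Om_M\ \to\ \pi^{-m}\int_{\C^m}|p|^2e^{E-|v|^2}\,dv.$$
\end{lem}

\begin{proof}
Let $\chi$ be a cutoff supported in $|\zeta|<r_0$ and equal to $1$ on $|\zeta|\le r_0/2$. The $\bar\partial$ of $\chi\,(N/\pi)^{m/2}p(\sqrt N\zeta)e^N$ has norm $O(e^{-cN})$. By H\"ormander's estimate, a correction of norm $O(e^{-cN})$ makes this section holomorphic. Since $E_N=O(\sqrt N)$ from above, the correction does not affect the limits. For the main term we use dominated convergence, with majorant $C|p|^2e^{C|v|-|v|^2/2}$.
\end{proof}

If $\Om_M$ is replaced by any smooth volume form $\vartheta\,\Om_M$, all our proofs remain valid once $\wh\si$ is multiplied by $\vartheta(z)^{1/2}$. We use this only in \S\ref{droplet}.

\subsection{Probability}
The inner product defines a complex Gaussian measure on $H^0(M,L^N)$. As in \cite[\S3]{SZZ}, conditioning on the linear condition $\si\in\scal_N^l$ gives the Gaussian measure of the restricted inner product, whose covariance is $\Pi_N^l$. Wherever $\Pi^l_N$ is positive on the diagonal, the probabilistic Poincar\'e--Lelong formula for systems (\cite[Prop.~2.1--2.2]{SZ2}; see \cite[\S5]{SZZ} for the passage to a blow-up when there are base points) gives
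\begin{equation}\label{PL}
K_k^N(\,\cdot\,|V,l)=\Big(\frac i{2\pi}\ddbar\log\wh\Pi_N^l(v,v)\Big)^k.
\end{equation}

\subsection{Half-spaces in the Bargmann--Fock space}
Let $\nu$ be the standard Gaussian measure on $\R$, and write $v=(v_1,v'')$. The Bargmann transform
$$f(v)=\int_\R g(y,v'')\,e^{yv_1-v_1^2/2}\,d\nu(y)$$
is a unitary map from $L^2(\nu;\fcal(\C^{m-1}))$ onto $\fcal$, and it takes polynomials to polynomials. Put $d\mu_f=\|g(y,\cdot)\|^2d\nu(y)$, and let
$$\fcal_x=\{f\in\fcal:\ \mu_f(-\infty,x)=0\}.$$
Since
$$\int_x^\infty e^{y(v_1+\bar v_1')-v_1^2/2-\bar v_1'^2/2}\,d\nu(y)=e^{v_1\bar v_1'}\,\Phi(v_1+\bar v_1'-x),$$
the reproducing kernel of $\fcal_x$ is $K_x$. For $b\ge0$ we set
$$E_b(v)=b\,(v_1+\bar v_1-x)+b^2/2.$$

\begin{lem}\label{fock}
Let $f\in\fcal$.
\begin{enumerate}
\item[(i)] $\displaystyle\pi^{-m}\int|f|^2e^{-E_b-|v|^2}dv=\int e^{-b(y-x)}d\mu_f(y)$.
\item[(ii)] If $|f|^2e^{-|v|^2}\le Ce^{E_b}$ on $\C^m$ for all $b\ge0$, with $C$ independent of $b$, then $f\in\fcal_x$.
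\end{enumerate}
\end{lem}

\begin{proof}
By fixing or integrating over $v''$, we may assume $m=1$. Write $v=\alpha+i\beta$. Plancherel's formula gives
$$\int|f|^2e^{-|v|^2}d\beta=\int|g(y)|^2e^{-y^2/2}e^{-(2\alpha-y)^2/2}\,dy.$$
Thus the image of $\pi^{-1}|f|^2e^{-|v|^2}dv$ under $v\mapsto v+\bar v$ is $\mu_f*\nu$. This proves (i).

For (ii), let $G(v)=\int g(y)e^{(y-x)v}d\nu=e^{v^2/2-xv}f(v)$. For $2\alpha\le x$ we take $b=x-2\alpha$ and obtain
$$|G(v)|^2\le C\,e^{2\alpha^2-2x\alpha-(x-2\alpha)^2/2}=Ce^{-x^2/2}.$$
Split $G=G_-+G_+$ according to $y<x$ and $y>x$. Then $G_+$ is bounded on $2\alpha\le x$, and $G_-$ is bounded on $2\alpha\ge x$. So $G_-$ is a bounded entire function. It tends to $0$ as $v\to+\infty$, hence vanishes identically. By uniqueness of the Fourier transform, $g=0$ a.e.\ on $y<x$.
\end{proof}

\section{The geodesic ray of the condition}\label{ray}

Functions $u(z,s)=u_s(z)$ will be regarded as functions of $(z,w)$, where $w\in\C$ and $s=w+\bar w$. Dots denote $s$-derivatives, so $u_w=\dot u$ and $u_{w\bar w}=\ddot u$. In this section we construct smooth functions $u^S$ on $M\times[0,S]$, for $S\ge2$, and prove the following.

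\begin{prop}\label{regularity}
As $S\to\infty$, a subsequence of the $u^S$ converges uniformly on $M\times[0,1]$ to a Lipschitz function $u$ with $u_0=0$ and
\begin{equation}\label{three}
dd^cu_s\le Cs\,\om,\qquad|\nabla u_s|\le Cs,\qquad0\le\ddot u\le C.
\end{equation}
As a function of $(z,w)$, $u$ is $\om$-psh and $(\om+dd^cu)^{m+1}=0$. The function $H_0=\dot u_0$ is Lipschitz, $dd^cH_0\le C\om$, and
\begin{equation}\label{taylor}
sH_0\le u_s\le sH_0+Cs^2.
\end{equation}
\end{prop}

All constants in this section are independent of $S$.

\subsection{The Aubin--Yau inequality}
Let $\Om$ be a \kahler metric, given in holomorphic coordinates, and let $\lcal=\Om^{a\bar b}\partial_a\partial_{\bar b}$. For any coordinate direction, labelled $1$, we have
\begin{equation}\label{AY}
\lcal\log\Om_{1\bar1}\ \ge\ (\log\det\Om)_{1\bar1}\big/\Om_{1\bar1}.
\end{equation}
Indeed, $(\log\det\Om)_{1\bar1}=\lcal\Om_{1\bar1}-|\partial_1\Om|_\Om^2$, and the Cauchy--Schwarz inequality gives $|\partial\Om_{1\bar1}|^2_\Om\le\Om_{1\bar1}|\partial_1\Om|^2_\Om$.

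Suppose that $\Om$ is defined on $M$, or on the product of $M$ with a strip. Let $T=\operatorname{tr}_\Om\om$, and let $\la$ be the largest eigenvalue of $\Om|_{TM}$ with respect to $\om$. Suppose that $\chi$ is smooth and that $\log\la-\chi$ has an interior maximum. Take a normal chart there in which $\partial_1$ is an eigenvector for $\la$. Then $\log(\Om_{1\bar1}/g_{1\bar1})-\chi$ has a local maximum at the same point, so \eqref{AY} gives
\begin{equation}\label{AY2}
\lcal\chi\ \ge\ (\log\det\Om)_{1\bar1}/\la-C_1T
\end{equation}
at that point, with $C_1$ depending only on $(M,\om)$. We put $B=C_1+1$.

\subsection{The far endpoint}
Lelong numbers of $\om$-psh functions are uniformly bounded. So we can fix $t_0$ such that the family in \eqref{env} is empty for $t\ge t_0$. Let
$$\theta_S=t_0\log(1+e^S\rho).$$
Then $0\le\theta_S\le CS$ and $dd^c\theta_S\le Ce^S\om$. We approximate the envelope of $\theta_S$ by the method of Berman \cite{B3}.

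\begin{lem}\label{endpoint}
There is a smooth function $\psi_S$ such that
$$0\le\psi_S\le\theta_S+1,\qquad0<\om+dd^c\psi_S\le e^{CS}\om,$$
and such that every $\om$-psh function $\phi\le\theta_S$ satisfies $\phi\le\psi_S+1$.
\end{lem}

\begin{proof}
By the Aubin--Yau theorem \cite{Y}, for each $\beta>0$ there is a \kahler metric $\Om=\om+dd^c\psi$ with $\Om^m=e^{\beta(\psi-\theta_S)}\om^m$. We take $\beta$ large, depending on $S$.

At a minimum of $\psi$ we have $\Om\ge\om$, so $\psi\ge\theta_S\ge0$ there. At a maximum of $\psi-\theta_S$ we have $\Om\le Ce^S\om$, so $\psi-\theta_S\le CS/\beta\le1$.

Let $\phi\le\theta_S$ be $\om$-psh. At a maximum of $(1-\beta^{-1})\phi-\psi$ we have $\Om\ge\beta^{-1}\om$, so $\psi\ge\theta_S-m\beta^{-1}\log\beta$ there. The maximum is therefore at most $m\beta^{-1}\log\beta$. Hence $\phi\le\psi+\beta^{-1}(CS+m\log\beta)\le\psi+1$.

Finally, apply \eqref{AY2} with $\chi=B\psi$. Since $\lcal\psi=m-T$, at the maximum of $\log\la-B\psi$ we get
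$$\beta(\la-1-Ce^S)\le Bm\la+C.$$
For large $\beta$ this gives $\la\le Ce^S$ at that point. As $0\le\psi\le CS$, it follows that $\la\le e^{CS}$ everywhere.
\end{proof}

\subsection{Approximate geodesics}
By a theorem of Chen \cite{Ch} (see also \cite{Bl}), for each $\ep>0$ there is a smooth function $u=u^S$ on $M\times[0,S]$ such that $\Om=\om+dd^cu$ is a \kahler metric in the variables $(z,w)$ and
\begin{equation}\label{epsgeo}
\det\Om=\ep\det g,\qquad u_0=0,\qquad u_S=\psi_S.
\end{equation}
Put $\de=\ep^{1/(m+1)}$. We choose $\ep=\ep_S$ so small that $\de S^2\le1$, and smaller than some fixed constants that arise below. In particular $\sqrt\ep\,S\le1$.

If $\phi$ is $\om$-psh on $M$ and $t\in\R$, with $\phi\le0$ and $\phi+tS\le\psi_S$, then
\begin{equation}\label{comparison}
(1-\de)(\phi+ts)+\de s(s-S)\ \le\ u.
\end{equation}
Indeed, this holds for $s=0$ and $s=S$. At an interior maximum of the left side minus $u$ we would have $\det\Om\ge2\de^{m+1}\det g$, contradicting \eqref{epsgeo}. Taking $\phi=0$ and $t=0$, and using $\ddot u>0$ for the upper bound, we get
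\begin{equation}\label{C0}
-s\le u\le Cs.
\end{equation}

Let $\om_s=\om+dd^cu_s$ be the restriction of $\Om$ to $TM$. Let $W=\Om^{w\bar w}$, and let $\xi$ be the $(1,0)$-gradient of $\dot u_s$ with respect to $\om_s$. Inverting the block matrix $\Om$ gives
\begin{equation}\label{block}
\ddot u=|\xi|^2_{\om_s}+W^{-1},\qquad W=\frac{\om_s^m}{\ep\,\om^m},\qquad T=\operatorname{tr}_{\om_s}\om+W|\xi|_\om^2.
\end{equation}
By the arithmetic-geometric mean inequality, $WT^m\ge1/\ep$. Therefore
\begin{equation}\label{large}
T+\sqrt\ep\,W\ \ge\ \ep^{-1/(2m+2)}.
\end{equation}
We also note that $\lcal u=m+1-T$, and that $\lcal k(s)=Wk''(s)$ for any function $k$ of $s$.

\begin{proof}[Proof of Proposition \ref{regularity}]
We prove \eqref{three} for $u=u^S$, in three steps.

\medskip\noindent\emph{The Hessian in $z$.} Let $\chi=Bu+As+\sqrt\ep\,s(S-s)$. By Lemma \ref{endpoint} we can choose $A\ge B$, independent of $S$, so that $\log\la\le\chi$ for $s=S$. For $s=0$ both sides vanish, and $\chi\ge0$ by \eqref{C0}.

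Suppose that $\log\la-\chi$ has a positive maximum. It is interior, and $\la\ge1$ there. So \eqref{AY2} and \eqref{epsgeo} give
$$B(m+1-T)-2\sqrt\ep\,W\ \ge\ -C-C_1T.$$
That is, $T+2\sqrt\ep\,W\le C$, which contradicts \eqref{large} for small $\ep$. Hence $\log\la\le\chi\le Cs$, and
\begin{equation}\label{hess}
-\om\le dd^cu_s\le Cs\,\om\qquad(0\le s\le2).
\end{equation}

\medskip\noindent\emph{The gradient in $z$.} By \eqref{C0} and \eqref{hess}, $u_s$ and its Laplacian are bounded for $s\le2$. So $|\nabla u_s|\le C$ there. We improve this by a barrier argument of the kind used in \cite{G,Ch}.

Take a normal chart at a point $z$, and let $D$ be a real coordinate derivative. Differentiating \eqref{epsgeo} gives $\lcal D(\eta+u)=D\log\det g$, so $|\lcal Du|\le C(1+T)$. On $\{|\zeta|\le r_0/2\}\times[0,2]$ consider
$$\chi=A_1|\zeta|^2+A_2\big(u+s+s(3-s)\big).$$
If $A_1$ and $A_2$ are large, then $\chi\ge|Du|$ on the boundary of this region; recall that $Du=0$ for $s=0$. If also $A_2$ is large compared with $A_1$, then
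$$\lcal(\chi\pm Du)\le C+A_2(m+1)-\tfrac12A_2T-2A_2W.$$
By \eqref{large} this is negative for small $\ep$. The minimum principle gives $|Du|\le\chi$ throughout the region. At $\zeta=0$ we obtain $|\nabla u_s(z)|\le Cs$. In particular $|\nabla\dot u_0|\le C$, so $\ddot u_0\le C$ by \eqref{block}.

\medskip\noindent\emph{The second derivative in $s$.} The function $\log\ddot u+2\log(2-s)-u$ attains its maximum on $M\times[0,2)$, and it is bounded above for $s=0$. Suppose the maximum is interior, and put $W'=W/(2-s)^2$. By \eqref{AY} in the direction $w$, we have $\lcal\log\ddot u\ge0$. So at the maximum,
$$T\le m+1+2W'.$$
By \eqref{large}, $W'\ge1$ for small $\ep$, and hence $T\le CW'$. Now \eqref{block} and \eqref{hess} give
$$\ddot u\le C\,T/W+1/W\le C(2-s)^{-2}$$
at the maximum. The function is therefore bounded above, and $\ddot u\le C$ for $s\le1$.

\medskip
By these estimates and \eqref{C0}, the $u^S$ are uniformly Lipschitz on $M\times[0,1]$. A subsequence converges uniformly, and \eqref{three} passes to the limit. Since $\ep_S\to0$, the Monge--Amp\`ere equation follows from the continuity theorem of Bedford and Taylor \cite{BT}. The bound on $\ddot u$ gives \eqref{taylor}. Thus $u_s/s\to H_0$ uniformly, and the remaining properties of $H_0$ follow from \eqref{three}.
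\end{proof}

\section{Proof of Theorem \ref{unscaled}}

From now on $u$ is the limit in Proposition \ref{regularity}.

\subsection{Two inequalities}

\begin{prop}\label{two}
Let $0\le s\le1$.
\begin{enumerate}
\item[(i)] We have $\phi_t\le u_s-ts$ for all $t\ge0$. Consequently, every $\si\in\scal_N^l$ satisfies
$$|\si|^2\le CN^m\|\si\|^2\,e^{Nu_s-ls}\quad\text{on }M.$$
\item[(ii)] For $N$ large, all $l\ge0$ and all $\si\in H^0(M,L^N)$,
$$\dist(\si,\scal_N^l)^2\le e^{Cs}\int_M|\si|^2\,e^{-(Nu_s-ls)}\,\Om_M.$$
\end{enumerate}
The constants are independent of $N$, $l$, $s$ and $\si$.
\end{prop}

\begin{proof}
(i) Let $\phi\le0$ be $\om$-psh with $\phi\le t\log\rho+A$. Then $t<t_0$, so $\phi+tS-A\le\theta_S$. By Lemma \ref{endpoint}, $\phi+tS-A-1\le\psi_S$. Apply \eqref{comparison} with $t-(A+1)/S$ in place of $t$, and let $S\to\infty$. This gives $\phi+ts\le u_s$. For the second assertion, take $\phi=\frac1N\log(|\si|^2/\sup|\si|^2)$ and $t=l/N$, and use \eqref{sup}.

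(ii) Choose $C_0$ so that the metric on $K_M^{-1}$ defined by the volume form has curvature form at least $-C_0\om$. Let $N\ge C_0$, and put
$$\|\si\|_s^2=\int_M|\si|^2e^{-(N-C_0)u^S_s}\,\Om_M\qquad(0\le s\le S).$$
This is the canonical $L^2$ norm on $H^0(M,K_M\otimes G)$, where $G=L^N\otimes K_M^{-1}$ carries a smooth metric with semipositive curvature in the variables $(z,w)$. By Berndtsson's theorem \cite[Theorem~1.2]{Bn}, such norms define a vector bundle with semipositive curvature over the strip. Hence, for each nonzero linear functional $\Lambda$ on $H^0(M,L^N)$, the logarithm of the dual norm $\|\Lambda\|_s$ is a convex function of $s$.

We claim that if $\Lambda$ vanishes on $\scal_N^l$, then
\begin{equation}\label{growth}
\|\Lambda\|_S^2\le C_{N,\Lambda}\,e^{(l+C_2)S},
\end{equation}
where $C_2$ depends only on $V$, and $C_{N,\Lambda}$ is independent of $S$.

Let $\varpi$ be a log resolution of $\ical$, so that $\ical$ pulls back to $\mathcal O(-\sum a_iD_i)$. Then $\si\in\scal_N^l$ if and only if $\varpi^*\si$ vanishes to order at least $a_il$ along each $D_i$. Near a general point of $D_i$, choose a frame and coordinates $\zeta$ with $D_i=\{\zeta_1=0\}$. There $\varpi^*\rho\asymp|\zeta_1|^{2a_i}$ and $\varpi^*\Om_M\asymp|\zeta_1|^{2k_i}d\zeta$, for some $k_i\ge0$.

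The annihilator of $\scal_N^l$ is spanned by the Taylor coefficients of $\varpi^*\si$ at these points whose degree $j$ in $\zeta_1$ is less than $a_il$. So we may assume that $\Lambda$ is one of them. Consider the polydisc
$$|\zeta_1|\le re^{-S/(2a_i)},\qquad|\zeta_2|,\dots,|\zeta_m|\le r,$$
with $r$ small and fixed. On it, $u^S_S=\psi_S\le\theta_S+1$ is bounded independently of $S$. By orthogonality of the monomials,
$$\|\si\|_S^2\ge c_{N,\Lambda}\,|\Lambda(\si)|^2e^{-S(j+k_i+1)/a_i}.$$
This proves \eqref{growth} with $C_2=\max_i(k_i+1)/a_i$.

Now suppose also that $\|\Lambda\|_0=1$. Convexity and \eqref{growth} give
$$|\Lambda(\si)|^2\le C_{N,\Lambda}^{s/S}\,e^{(l+C_2)s}\,\|\si\|_s^2.$$
Let $S\to\infty$ along the subsequence, and use $u_s\le Cs$ to replace $N-C_0$ by $N$. The supremum of $|\Lambda(\si)|$ over all such $\Lambda$ is $\dist(\si,\scal_N^l)$, so (ii) follows.
\end{proof}

\subsection{Identification of the initial velocity}
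We show that $H_0=H$. Taking $t=0$ in Proposition \ref{two}(i) gives $H_0\ge0$.

Let $t>H_0(z)$. By Proposition \ref{two}(i) and \eqref{taylor},
$$\phi_t(z)\le-s(t-H_0(z))+Cs^2\qquad(0\le s\le1).$$
If $t<t_0$, we take $s$ to be a small fixed multiple of $t-H_0(z)$. We obtain $\phi_t(z)<0$, and in the same way
$$\Pi_N^{tN}(z,z)\le CN^me^{-cN(t-H_0(z))^2}.$$
If $t\ge t_0$, then $\phi_t=-\infty$ and $\scal_N^{tN}=0$.

Let $0\le t<H_0(z)$. Take the peak sections $\si_N^1$ at $z$, with $p=1$, and let $s=N^{-1/2}$. Since $H_0$ is Lipschitz, \eqref{taylor} gives $-Nu_s+NsH_0(z)\le C\sqrt N\dist(\cdot,z)$. By Proposition \ref{two}(ii) and Lemma \ref{peak},
$$\dist(\si^1_N,\scal_N^{tN})^2\le Ce^{-\sqrt N(H_0(z)-t)}\to0.$$
So there are $\si_N\in\scal_N^{tN}$ with $\|\si_N\|\to1$ and $\wh\si_N(0)\to1$. By \eqref{extremal}, $\Pi_N^{tN}(z,z)/\Pi_N(z,z)\to1$. By \eqref{sup}, $|\si_N(z)|^2\ge c\sup|\si_N|^2$, so $\phi_t(z)\ge N^{-1}\log c$ for all large $N$. Hence $\phi_t(z)=0$.

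Thus $H_0=H$, and Theorem \ref{unscaled} follows from Proposition \ref{regularity}.\qed

\section{Proof of Theorem \ref{scaled}: The scaled conditional kernel}

To obtain both assertions at once, we consider points $z_N$, normal charts at these points, and numbers $a>0$ and $l_N$ such that
\begin{gather}
\sqrt N\big(H(z_N+v/\sqrt N)-H(z_N)\big)\to a(v_1+\bar v_1)\qquad(v\in\C^m),\label{diff}\\
l_N=NH(z_N)+xa\sqrt N+o(\sqrt N).\notag
\end{gather}
Condition \eqref{diff} holds if $z_N=z$ is a regular point. It also holds if $z_N$ converges to a regular point near which $H$ is $C^1$, and the charts satisfy \eqref{adapted}. It therefore suffices to prove that $\wh\Pi_N^{l_N}\to K_x$ in this situation.

\subsection{The scaling limit of the ray}

\begin{lem}\label{blowup}
Locally uniformly in $v\in\C^m$ and $\tau\ge0$,
$$U_N(v,\tau):=Nu\Big(z_N+\frac v{\sqrt N},\frac\tau{\sqrt N}\Big)-\tau\sqrt NH(z_N)\ \longrightarrow\ \tau a(v_1+\bar v_1)+\frac{\tau^2a^2}2.$$
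\end{lem}

\begin{proof}
By \eqref{three}, on compact sets and for $N$ large,
$$|\nabla_vU_N|\le C\tau,\qquad|\partial_\tau U_N|\le C(|v|+\tau),\qquad0\le\partial_\tau^2U_N\le C.$$
So every subsequence has a further subsequence converging locally uniformly to some function $U$. By \eqref{taylor} and \eqref{diff},
\begin{equation}\label{bounded}
0\le U(v,\tau)-\tau a(v_1+\bar v_1)\le C\tau^2\qquad\text{for all }v\in\C^m.
\end{equation}
The first bound in \eqref{three} shows that the complex Hessian of $U_N$ in $v$ is at most $C\tau/\sqrt N$. Hence $-U(\cdot,\tau)$ is plurisubharmonic.

For fixed $\tau$, the function $\tau a(v_1+\bar v_1)-U(v,\tau)$ is thus plurisubharmonic and bounded on $\C^m$. By Liouville's theorem it is constant. So
$$U=\tau a(v_1+\bar v_1)+k(\tau),$$
where $k$ is $C^{1,1}$ and, by \eqref{bounded}, $k(0)=k'(0)=0$.

Put $\tau=w+\bar w$. The functions $N\eta(v/\sqrt N)+U_N$ are plurisubharmonic in $(v,w)$ and have zero Monge--Amp\`ere measure. By \cite{BT}, the same is true of their limit $|v|^2+U$. The determinant of the complex Hessian of this limit is $k''-a^2$. Therefore $k=a^2\tau^2/2$.
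\end{proof}

Fix $b\ge0$ and take $s=b/(a\sqrt N)$. The lemma says that
\begin{equation}\label{key}
(Nu_s-l_Ns)(z_N+v/\sqrt N)\ \to\ E_b(v).
\end{equation}
Since $H$ is Lipschitz, \eqref{taylor} also gives
\begin{equation}\label{dominate}
-(Nu_s-l_Ns)\le C_b\big(1+\sqrt N\dist(\cdot,z_N)\big)\quad\text{on }M.
\end{equation}

\subsection{The upper bound}
Fix $v^0\in\C^m$, and let $\si_N\in\scal_N^{l_N}$ attain the supremum \eqref{extremal} at $v^0$. By \eqref{sup} and Montel's theorem, every subsequence of the $\wh\si_N$ has a further subsequence converging locally uniformly to an entire function $f$. By Fatou's lemma, $\|f\|\le1$.

Proposition \ref{two}(i) and \eqref{key} give
$$|f(v)|^2e^{-|v|^2}\le Ce^{E_b(v)}\qquad(v\in\C^m,\ b\ge0),$$
with $C$ independent of $b$. So $f\in\fcal_x$ by Lemma \ref{fock}(ii), and $|f(v^0)|^2\le K_x(v^0,v^0)$. Therefore
$$\limsup\wh\Pi_N^{l_N}(v^0,v^0)\le K_x(v^0,v^0).$$

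\subsection{The lower bound}
Let $f=K_x(\cdot,v^0)\in\fcal_x$, so that $f(v^0)=\|f\|^2=K_x(v^0,v^0)>0$. Let $\de>0$. The measure $\mu_f$ is carried by $(x,\infty)$, so we can choose $b$ with
$$\int e^{-b(y-x)}d\mu_f<\de^2.$$
Polynomials are dense in the $L^2$ space of the measure $(1+e^{-by})\,d\nu$, since this measure has all exponential moments. Hence there is a polynomial $p$ on $\C^m$ with
$$\|p-f\|<\de,\qquad\int e^{-b(y-x)}d\mu_p<\de^2.$$

Let $\si_N$ be the orthogonal projection of $\si_N^p$ onto $\scal_N^{l_N}$. We apply Proposition \ref{two}(ii) with $s=b/(a\sqrt N)$. By \eqref{key}, \eqref{dominate}, Lemma \ref{peak} and Lemma \ref{fock}(i),
$$\limsup\|\si_N-\si_N^p\|^2\le\pi^{-m}\int|p|^2e^{-E_b-|v|^2}dv<\de^2.$$
By \eqref{sup}, it follows that $\liminf|\wh\si_N(v^0)|\ge\|f\|^2-C\de$, where $C$ depends on $v^0$ but not on $\de$. Also $\limsup\|\si_N\|\le\|f\|+\de$. Using \eqref{extremal} and letting $\de\to0$, we get
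$$\liminf\wh\Pi_N^{l_N}(v^0,v^0)\ge K_x(v^0,v^0).$$

We have proved convergence on the diagonal. The kernels $\wh\Pi_N^{l_N}(v,v')$ are holomorphic in $(v,\bar v')$, and they are locally uniformly bounded by \eqref{sup}. Any subsequential limit agrees with $K_x$ for $v=v'$, hence everywhere. This proves Theorem \ref{scaled}.\qed

\subsection{Proofs of the corollaries}\label{corproofs}
By Rademacher's theorem, $H$ is differentiable almost everywhere. So the integral of $|\nabla H|$ over the set of non-regular points is zero. By the coarea formula, for almost every $t$ this set meets $\{H=t\}$ in a set of $(2m-1)$-dimensional measure zero. Since $H=0$ on $V$, the level set $\{H=t\}$ separates $M$ for $0<t<\max H$, and so has positive $(2m-1)$-dimensional measure. Theorem \ref{scaled} with $x=0$ now gives Corollary \ref{ae}(i).

If $V$ is a submanifold, Ross and Witt Nystr\"om \cite{RW2} proved that for small $t>0$ the sets $\{\phi_t<0\}$ are tubular neighborhoods of $V$. They are the sublevel sets of a smooth function near $V$, the Hamiltonian of a circle action with fixed set $V$. This action is in general not holomorphic. Thus $H$ is smooth near $V$ and has no critical points there other than the points of $V$. Corollary \ref{ae}(ii) follows from the uniform part of Theorem \ref{scaled}.

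Finally, the convergence in Theorem \ref{scaled} holds with all derivatives, by the Cauchy estimates, and $K_x(v,v)>0$. So Corollary \ref{zeros} follows from \eqref{PL}.\qed

\section{Comparison with the edge of a droplet}\label{droplet}

For $m=1$, $K_0$ is the edge kernel of random normal matrices \cite{HW1,CW}. The higher dimensional analogues of these ensembles are the determinantal processes defined by weighted polynomials on $\C^m$. Their bulk asymptotics are due to Berman \cite{B2}, and their edge behavior was found for certain quadratic weights by Molag \cite{Mo}. A bound on the degree is a vanishing condition along the hyperplane at infinity, so our theorem applies to them.

Let $Q$ be smooth and strictly plurisubharmonic on $\C^m$, with $Q(z)/\log|z|\to\infty$ as $|z|\to\infty$. Let $B_{N,t}$ be the reproducing kernel of the polynomials of degree at most $tN$ in $L^2(e^{-NQ}dz)$. The \emph{droplet} $A_t$ is the set where $Q$ equals the supremum of all plurisubharmonic functions $\phi\le Q$ with $\phi\le t\log(1+|z|^2)+O(1)$.

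\begin{theo}
For almost every $t>0$, and for almost every $z\in\partial A_t$ with respect to $(2m-1)$-dimensional Hausdorff measure, the following holds. In a normal chart at $z$ for the metric $e^{-Q}$, with $\Re\zeta_1$ increasing along the inner normal,
$$\frac{(\pi/N)^m}{\det(Q_{i\bar j}(z))}\,B_{N,t}\Big(z+\frac v{\sqrt N},\,z+\frac{v'}{\sqrt N}\Big)\ \longrightarrow\ K_0(v,v')$$
locally uniformly. Here $B_{N,t}$ is written in the frame of the chart, and the determinant is taken in the standard coordinates of $\C^m$.
\end{theo}

\begin{proof}
It suffices to consider $t\le t_1$, for a fixed $t_1$. Put
$$\Gamma(z)=\max_{|z'|\le1}Q(z')+1+(t_1+1)\log(1+|z|^2),$$
and choose $R\ge2$ with $Q>\Gamma$ for $|z|\ge R$. Choose an integer $d>t_1+1$ and a constant $d'$ such that $d\log(1+|z|^2)-d'$ is less than $Q$ for $|z|\le R$ and greater than $Q$ for $|z|=2R$. Let $\wt Q$ be a regularized maximum of these two functions on $|z|\le2R$, extended by $d\log(1+|z|^2)-d'$ outside.

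Then $\wt Q=Q$ for $|z|\le R$, and $\wt Q>\Gamma$ for $|z|\ge R$. Moreover, $e^{-\wt Q}$ defines a smooth positively curved metric on $L=\mathcal O(d)\to\CP^m$. Let $V$ be the hyperplane at infinity, and give $\CP^m$ a smooth volume form equal to $dz$ on $|z|\le R$. The polynomials of degree at most $tN$ form the space $\scal_N^{(d-t)N}$.

A plurisubharmonic function with $\phi\le t\log(1+|z|^2)+O(1)$ satisfies
\begin{equation}\label{BW}
\phi(z)\le\max_{|z'|\le1}\phi(z')+t\log^+|z|^2.
\end{equation}
Hence $Q$ and $\wt Q$ have the same droplets for $t\le t_1$, and these lie in $|z|<R$. Thus $A_t=\{\phi_{d-t}=0\}$ and $\partial A_t\subset\{H=d-t\}$.

Now apply \eqref{BW} to $\frac1N\log|p|^2$, where $\deg p\le tN$. Together with the mean value inequality on balls of radius $N^{-1/2}$, this shows that for either weight the integral of $|p|^2$ over $|z|\ge R$ is at most $CN^me^{-N}$ times its integral over $|z|\le R$. The two norms on these polynomials therefore agree up to a factor $1+o(1)$, and so do the two reproducing kernels on the diagonal. The theorem follows from Corollary \ref{ae}(i), with the change of volume form noted in \S\ref{geom}. As before, convergence off the diagonal follows by holomorphy.
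\end{proof}

\end{document}
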